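# Blow up of the critical norm for the energy super critical defocusing Schrödinger equation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $iu_t=-\Delta u+|u|^{p-1}u$ in $\mathbb R^3$ for $p>5$. The scaling invariant space $\dot H^{s_c}$ then lies above the energy space, and smooth solutions may form singularities. Without any symmetry assumption or a priori bound, we prove that an $H^2$ solution either scatters or has a critical norm which tends to infinity. If it blows up at a finite time $T$, then
$$\|u(t)\|_{\dot H^{s_c}}\ge c_p\,|\log(T-t)|^{1/2}\quad\text{for all $t$ close to $T$.}$$
The exponent $1/2$ is attained by self similar blow up.

## 1. Introduction

### 1.1. The equation and the question

Let $p>5$ be a real number, let $f(z)=|z|^{p-1}z$, and consider
$$iu_t=-\Delta u+f(u),\qquad u(0)=u_0\in H^2(\mathbb R^3).\tag{1}$$
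There is a unique maximal solution $u\in C([0,T),H^2)\cap C^1([0,T),L^2)$, see [Ca]. Since $\|f(u)\|_{H^2}\lesssim\|u\|_{L^\infty}^{p-1}\|u\|_{H^2}$, the solution is unbounded on $[0,T)\times\mathbb R^3$ whenever $T<\infty$. The mass and the energy
$$\int|u|^2,\qquad \frac12\int|\nabla u|^2+\frac1{p+1}\int|u|^{p+1}$$
are conserved. Set
$$\sigma=\frac2{p-1}\in\Big(0,\frac12\Big),\qquad s_c=\frac32-\sigma\in\Big(1,\frac32\Big).$$
The scaling $u_\lambda(t,x)=\lambda^\sigma u(\lambda^2t,\lambda x)$ preserves (1) and the $\dot H^{s_c}$ norm. The conservation laws do not control this norm.

For $p=5$ all solutions are global and scatter [CKSTT]. Above the energy critical power, Merle, Raphaël, Rodnianski and Szeftel [MRRS] constructed smooth blow up solutions in some dimensions $d\ge5$. Buck, Carballeira, Gómez-Serrano and Shi [BCGS] recently constructed asymptotically self similar ones in dimensions $3,4,5$, in particular for (1) with $p=27$.

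For the focusing equation with $0<s_c<1$, Merle and Raphaël [MR] proved that the critical norm of a radial blow up solution is at least $|\log(T-t)|^\gamma$, for some $\gamma>0$ and all $t$ near $T$. We ask the same question for (1).

Earlier work on the defocusing problem shows, following Kenig and Merle [KM], that a solution which is bounded in $\dot H^{s_c}$ on its whole lifespan is global and scatters. For $s_c>1$, see Killip and Visan [KV] for $d\ge5$, [MMZ] and [DMMZ] for $d=4$, and Murphy [Mu] for radial solutions in $d=3$. Bulut [Bu] gave a quantitative version for radial solutions of (1) with $p=7$. Results of this type make the critical norm large along *some* sequence of times. They allow it to oscillate and to return infinitely often to a fixed size.

### 1.2. Reduction to a regularity criterion at one time

To exclude oscillations, one must draw conclusions from the critical norm at a single time, while at other times only the mass and the energy are available. Proposition 2 below is such a criterion. Roughly, if $u(t_0)$ is small in $\dot H^{s_c}$ around one frequency $N_0$, then the free evolution of $u(t_0)$ is bounded by $CN_0^\sigma$ at all later times. The higher frequencies of $u(t_0)$ need not be small. Its first consequence is a dichotomy.

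**Theorem 1 (Scattering or divergence of the critical norm).** *Let $p>5$ and $u_0\in H^2(\mathbb R^3)$, and let $T\in(0,\infty]$ be the lifespan of the solution of (1). Then exactly one of the following holds:*

*(i) $T=\infty$ and $e^{-it\Delta}u(t)$ converges in $H^2$ as $t\to\infty$;*

*(ii) $\lim_{t\to T}\|u(t)\|_{\dot H^{s_c}}=\infty$.*

*If (ii) holds with $T=\infty$ and $u_0\in L^1\cap H^2$, then $\|u(t)\|_{\dot H^{s_c}}\ge c(u_0)\,t^{\kappa/2}$ for large $t$, where $\kappa=\kappa(p)>0$.*

**Comments on Theorem 1**

*1. Other equations.* The passage from a $\limsup$ to a limit was made for Navier–Stokes by Seregin [Sg], after [ESS]. For radial waves, see Duyckaerts and Roy [DR] and Duyckaerts and Yang [DY]. Those proofs rest on backward uniqueness or on finite speed of propagation. Ours uses neither, and it involves no compactness argument.

*2. The initial data.* The regularity of $u_0$ enters the criterion quantitatively only through $\|e^{it\Delta}u_0\|_{L^\infty}$.

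### 1.3. The optimal blow up rate of the critical norm

Our main result is the following.

**Theorem 2 (Lower bound for the critical norm).** *Let $p>5$. There is $c_p>0$ such that every $H^2$ solution of (1) with $T<\infty$ satisfies*
$$\|u(t)\|_{\dot H^{s_c}}\ge c_p\,|\log(T-t)|^{1/2}\tag{2}$$
*for all $t$ close enough to $T$.*

**Comments on Theorem 2**

*1. Sharpness.* Suppose that $u$ blows up at the self similar rate, in the sense that
$$\sup_{0\le t<T}\Big[(T-t)^{\frac\sigma2}\|u(t)\|_{L^\infty}+(T-t)^{\frac{2-s_c}2}\|u(t)\|_{\dot H^2}\Big]<\infty.\tag{3}$$
Appendix A shows that then $\|u(t)\|_{\dot H^{s_c}}\le C|\log(T-t)|^{1/2}$ near $T$. The solution of [BCGS] for $p=27$ satisfies (3). Indeed, in self similar variables it is bounded in $\dot H^s\cap\dot H^k$ with $s<3/2$ and $k$ large, see Section 1.2 there. So the rate (2) is attained.

*2. Comparison with [MR].* We borrow from [MR] the principle that each scale between $\sqrt{T-t}$ and $1$ must carry part of the critical norm. We count scales in frequency instead of space, and the amount found at each scale is universal. This gives the exponent $1/2$. The theorem of [MR] also bounds the critical Lebesgue norm from below. We do not prove that analogue, and we do not treat $d\ge4$.

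The criterion is proved by an iteration over scales in the manner of [CKN]. Suppose that, after rescaling to a unit time interval, the large values of $u$ contribute at most $\varepsilon$ to $\iint|u|^p$. We write $u=v+w$, where $v$ is a free wave of amplitude $\varepsilon$, and estimate $w$ in three ways.

- Integrating a relative energy *backward* from the time at which $u$ is known gives $\|\nabla w\|_{L^2}\lesssim\varepsilon^{(s_c-1)/3}$.
- Integrating the mass *forward* from a well chosen time gives $\|w\|_{L^2}\lesssim\varepsilon$.
- Testing the momentum equation against a Monge–Ampère potential controls $\iint|w|^{p+5/3}$, however many concentration points $w$ has.

Together these improve $\varepsilon$ to $\varepsilon^{1+\sigma/6}$, up to arbitrarily small losses in the exponent.

Several ingredients come from elsewhere. The relative energy is that of Struwe [St]. The use of dispersion to control the distant past is as in Tao [T2], and our smallness hypothesis is a frequency envelope condition [T1]. Gaining integrability of the pressure from the momentum equation is classical for compressible fluids [Lio], and doing so with a Monge–Ampère potential is due to Serre [Se]. Serre's theorem requires a nonnegative stress tensor, which (1) does not have. We also need an estimate relative to $v$, whose mass is not controlled, so we prove the required version in full.

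Section 2 contains two perturbative estimates. Section 3 contains the pressure estimate and the regularity criterion. The theorems are deduced in Section 4.

**Notation.** We write $\|\cdot\|_r$ for the $L^r$ norm in space, and
$$G(w)=\|w\|_{H^1}^2+\|w\|_{p+1}^{p+1},\qquad [N]=\max(N,N^{-1}).$$
Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Frequencies $N,K$ and scales $\lambda,\nu$ are dyadic. The operator $P_{\le N}$ has symbol $\chi(|\xi|/N)$, and $P_N=P_{\le N}-P_{\le N/2}$, $P_{>N}=1-P_{\le N}$, $P_{\le\infty}=1$. Implicit constants may depend on $p$.

## 2. Two perturbative estimates

Let $q=\frac{6p-3}4>6$ and $s_1=\frac32-\frac3q$, so that $s_c<s_1<\frac32$. We use the space $X=\dot H^{s_1}+\dot H^1$, with norm
$$\|z\|_X=\big\|\min(|\xi|,|\xi|^{s_1})\,\hat z\big\|_2 .$$
Neither $e^{it\Delta}$ nor $P_{\le K}$ increases this norm. For $a>0$, let $f_a(z)=\chi(|z|/a)f(z)$.

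**Lemma 1 (Dispersion of the nonlinear term).** *Let $z\in H^2$ with $\|z\|_X\le B$, where $B\ge1$, and let $0<a\le a_0$. Then, with constants depending on $a_0$,*
$$\|f_a(z)\|_{H^1}+\|\nabla f_a(z)\|_{4/3}\lesssim B^pa^{3/2},\tag{4}$$
*and for $t\ne0$ and $K\le\infty$,*
$$\|P_{\le K}e^{it\Delta}f(z)\|_\infty\lesssim\min(K^3,|t|^{-3/2})\int_{|z|>a}|z|^p+(1+|t|^{-3/4})B^pa^{3/2}.\tag{5}$$

**Proof of Lemma 1**

By Sobolev embedding, $z\in L^q+L^6$ and $\nabla z\in L^{r_1}+L^2$ with norms $\lesssim B$, where $\frac1{r_1}=\frac13+\frac1q$. Put $z_a=\min(|z|,2a)$. As $q>6$, we have $\int z_a^q\lesssim B^q$, hence
$$\|z_a\|_r\lesssim B^{q/r}a^{1-q/r}\qquad(q\le r\le\infty).$$
Since $|f_a(z)|\le z_a^p$, this gives $\|f_a(z)\|_2\lesssim B^{q/2}a^{p-q/2}$, and $p-\frac q2=\frac{2p+3}8>\frac32$.

Next, $|\nabla f_a(z)|\lesssim z_a^{p-1}|\nabla z|$. To bound this in $L^2$ and in $L^{4/3}$ by Hölder's inequality, we need $z_a^{p-1}\in L^r$ for $0\le\frac1r\le\frac5{12}-\frac1q$. For such $r$,
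$$\|z_a^{p-1}\|_r\lesssim B^{q/r}a^{p-1-q/r},\qquad p-1-\frac qr\ge p-\frac{5q}{12}=\frac{6p+5}{16}>\frac32 .$$
This proves (4).

For (5), apply to $f-f_a$ the bound $\|P_{\le K}e^{it\Delta}\|_{L^1\to L^\infty}\lesssim\min(K^3,|t|^{-3/2})$. For $f_a$, use (4) and
$$\|e^{it\Delta}g\|_\infty\lesssim\|e^{it\Delta}g\|_2+\|\nabla e^{it\Delta}g\|_4\lesssim\|g\|_2+|t|^{-3/4}\|\nabla g\|_{4/3}.\qquad\square$$

**Lemma 2 (Relative energy).** *Let $I$ be a compact interval with $|I|\le2$, let $t_*\in I$, and let $u$ be an $H^2$ solution of (1) on $I$. Let $v\in C(I,H^2)\cap C^1(I,L^2)$ satisfy $|v|\le a_0$, and set $e=iv_t+\Delta v-f(v)$ and $w=u-v$. Then, with $C=C(p,a_0)$,*
$$\sup_IG(w)\le C\Big(G(w(t_*))+\|e\|_{L^1(I,H^1)}^2\Big)\exp\Big(C\int_I(\|v_t\|_\infty+\|e\|_\infty)\,dt\Big).$$

**Proof of Lemma 2**

Let $F(z)=|z|^{p+1}/(p+1)$ and
$$\mathcal H=\frac12\|\nabla w\|_2^2+\int\big[F(u)-F(v)-\operatorname{Re}(f(v)\bar w)\big].$$
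The integrand lies between $c|w|^{p+1}$ and $C(|w|^2+|w|^{p+1})$, so $\mathcal H+\|w\|_2^2\approx G(w)$. From $iw_t=-\Delta w+f(u)-f(v)-e$ we get
$$\mathcal H'=\operatorname{Re}\int e\,\bar w_t+\operatorname{Re}\int\big(f(u)-f(v)-Df(v)w\big)\bar v_t .$$
The second term is $O\big(\|v_t\|_\infty\int(|w|^2+|w|^p)\big)$. In the first term we substitute the equation for $w_t$ and integrate by parts. This bounds it by $C\|e\|_{H^1}\|w\|_{H^1}+C\|e\|_\infty\|w\|_p^p$.

Also $\|w\|_p^p\le G(w)$ and $\big|\frac d{dt}\|w\|_2^2\big|\lesssim G(w)+\|e\|_2\|w\|_2$. Hence
$$\Big|\frac d{dt}\big(\mathcal H+\|w\|_2^2\big)\Big|\lesssim(1+\|v_t\|_\infty+\|e\|_\infty)\,G(w)+\|e\|_{H^1}G(w)^{1/2},$$
and Gronwall's lemma applies. $\square$

## 3. The main Propositions

The first Proposition gains a factor $|w|^{2/3}$ over the potential energy, on average in time. Its constant does not depend on the mass or the energy of $v$.

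**Proposition 1 (Higher integrability of the pressure).** *Let $u$ be an $H^2$ solution of (1) on a compact interval $I$ with $|I|\le1$. Let $v\in C(I,L^2)$ solve $iv_t+\Delta v=0$ and have compact Fourier support. Put $w=u-v$. Assume that $0<m\le n$ and that, for all $t\in I$,*
$$\|v\|_\infty,\ \|w\|_2\le m,\qquad\|\nabla v\|_\infty,\ \|\nabla w\|_2\le n,\qquad\|w\|_{p+1}^{p+1},\ \big\||v|^{p+1}\big\|_{L^2\cap L^\infty}\le n^2 .$$
*Then*
$$\int_I\int|w|^{p+\frac53}\,dx\,dt\lesssim m^{2/3}n^2.\tag{6}$$

**Proof of Proposition 1**

**step 1** Conservation laws on a large torus.

For a function $z$, define
$$\rho(z)=|z|^2,\quad j(z)=2\operatorname{Im}(\bar z\nabla z),\quad\Sigma(z)=4\operatorname{Re}(\nabla\bar z\otimes\nabla z),\quad\Pi(z)=\tfrac{2(p-1)}{p+1}|z|^{p+1}.$$
The local conservation laws for $u$ read
$$\partial_t\rho+\operatorname{div}j=0,\qquad\partial_tj+\operatorname{div}\Sigma-\nabla\Delta\rho+\nabla\Pi=0.\tag{7}$$
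They hold for $v$ with the term $\nabla\Pi$ omitted.

Let $D\ge4$ be an integer and $\Omega=(\mathbb R/D\mathbb Z)^3$. For $Z\in L^1(\mathbb R^3)$, let $Z^\sharp=\sum_{k\in\mathbb Z^3}Z(\cdot+Dk)$. Since $v\in C(I,H^3)$, the sum over the unit lattice cubes $Q$ of $\sup_Q(|v|^2+|\nabla v|^2)$ converges uniformly on $I$. We may therefore fix $D$ so large that
$$(|v|^2)^\sharp\le2m^2,\qquad(|\nabla v|^2)^\sharp\le2n^2,\qquad\|(|v|^{p+1})^\sharp\|_{L^2\cap L^\infty(\Omega)}\le2n^2.\tag{8}$$

Let $\eta\ge0$ be smooth, even, of integral one and supported in the unit ball. For $0<r<1$, let $\eta_r=r^{-3}\eta(\cdot/r)$ and
$$\mathcal AZ=\eta_r*(Z^\sharp-\eta*Z^\sharp).$$
From now on,
$$\rho=\mathcal A(\rho(u)-\rho(v)),\quad j=\mathcal A(j(u)-j(v)),\quad\Sigma=\mathcal A(\Sigma(u)-\Sigma(v)),\quad\Pi=\mathcal A\,\Pi(u).$$
These fields are smooth on $\Omega$, have mean zero and satisfy (7). Moreover $\rho$ and $j$ are $C^1$ in time. Their norms and integrals are taken over $\Omega$. No constant below depends on $D$ or $r$.

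**step 2** Positivity up to constants.

Let $\Gamma(z)\ge0$ be the Hermitian $4\times4$ matrix $(\bar Z_\alpha Z_\beta)_{0\le\alpha,\beta\le3}$, where $Z=(z/m,\,2\nabla z/n)$. Write $\Gamma(u)-\Gamma(v)=\Gamma(w)+R$. The cross term satisfies
$$R\ge-\tfrac12\Gamma(w)-2\Gamma(v),\qquad|R|\lesssim(\operatorname{tr}\Gamma(v))^{1/2}(\operatorname{tr}\Gamma(w))^{1/2}.$$
We have $\|\Gamma(w)^\sharp\|_1\lesssim1$. By (8) and Cauchy–Schwarz, $\|\Gamma(v)^\sharp\|_\infty+\|R^\sharp\|_2\lesssim1$. Hence $\eta*(\Gamma(w)+R)^\sharp$ is bounded in $L^2\cap L^\infty$.

Set $\Gamma=\mathcal A(\Gamma(u)-\Gamma(v))$ and $\Gamma_1=\eta_r*\Gamma(w)^\sharp\ge0$. We conclude that, for some constant $C_0\ge1$,
$$\Gamma=\Gamma_1+\Gamma_2,\qquad\|\Gamma_1\|_1+\|\Gamma_2\|_2\lesssim1,\qquad\Gamma\ge\tfrac12\Gamma_1-C_0\,\mathrm{Id}.\tag{9}$$
For $1\le k,l\le3$, the entries of $\Gamma$ are
$$\Gamma_{00}=\frac\rho{m^2},\qquad\Gamma_{0k}=\frac{\partial_k\rho+ij_k}{mn},\qquad\operatorname{Re}\Gamma_{kl}=\frac{\Sigma_{kl}}{n^2}.$$

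Define
$$\theta=2C_0m^2,\qquad\mu=1+\frac\rho\theta,\qquad\rho_1=\eta_r*(|w|^2)^\sharp,\qquad S=\frac{\nabla\rho\otimes\nabla\rho+j\otimes j}{\theta\mu}.$$
Then $\mu$ has mean one, and by (9),
$$\mu\ge\frac12+\frac{\rho_1}{2\theta},\qquad\|\mu-1\|_{L^1+L^2}\lesssim1.\tag{10}$$
Cauchy–Schwarz for the nonnegative form $\Gamma+2C_0\mathrm{Id}$ gives $S\le\Sigma+2C_0n^2\,\mathrm{Id}$. Cauchy–Schwarz for $\Gamma_1$, together with (10), gives
$$\frac{\operatorname{tr}S}{n^2}\lesssim\frac{(\Gamma_1)_{00}\operatorname{tr}\Gamma_1+|\Gamma_2|^2}{1+(\Gamma_1)_{00}}\le\operatorname{tr}\Gamma_1+|\Gamma_2|^2 .$$

Finally, write $\Pi=\Pi_1+\Pi_2$ with $\Pi_1=\eta_r*\big(\Pi(u)1_{|w|>2|v|}\big)^\sharp\ge0$. We have $|u|\approx|w|$ where $|w|>2|v|$, and $|u|\le3|v|$ elsewhere. Thus $\|\Pi_1\|_1\lesssim n^2$ and, by (8), $\|\Pi_2\|_{L^2\cap L^\infty}\lesssim n^2$. With $P=\Sigma-S+\Pi_2\,\mathrm{Id}$, we have proved
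$$P\ge-Cn^2\,\mathrm{Id},\qquad\|P\|_{L^1+L^2}+\|S\|_1+\|\Pi_1\|_1\lesssim n^2.\tag{11}$$

**step 3** The multiplier.

We use the solvability of the periodic Monge–Ampère equation ([Li], see also [CL]). If $\mu$ is smooth, positive and of mean one on a flat torus, there is a unique smooth $\varphi$ of mean zero such that
$$H=\mathrm{Id}+\nabla^2\varphi>0,\qquad\det H=\mu.$$
We solve this at each time. The cofactor matrix $\mu H^{-1}$ is divergence free, so the linearized operator is $\operatorname{div}(\mu H^{-1}\nabla\,\cdot)$. It is invertible between Hölder spaces of mean zero functions. By the implicit function theorem, $\varphi\in C^1(I,C^2(\Omega))$.

Let $\Psi(x)=\min(x,x^2)$. A bound $\int\Psi(|Z|)\lesssim1$ is equivalent to $\|Z\|_{L^1+L^2}\lesssim1$. We have $x-1-\log x\gtrsim\Psi(|x-1|)$ for $x>0$, and the reverse inequality holds for $x\ge\frac12$. Let $h_1,h_2,h_3$ be the eigenvalues of $H$. Since $\int\Delta\varphi=\int(\mu-1)=0$, (10) yields
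$$\int\Psi(|\nabla^2\varphi|)\lesssim\int\sum_i(h_i-1-\log h_i)=\int(\mu-1-\log\mu)\lesssim1.\tag{12}$$

We claim that $\mathcal M(t)=\int j\cdot\nabla\varphi$ satisfies
$$|\mathcal M(t)|\lesssim mn\le n^2.\tag{13}$$
Let $\zeta=\nabla\varphi-\eta*\nabla\varphi$. By (12), $\|\zeta\|_{L^1+L^2}\lesssim1$.

The function $\psi=\frac12|x|^2+\varphi$ is convex on $\mathbb R^3$. On a unit ball $B$, the gradient of a convex function is bounded by a constant times the $L^1$ norm of the function on $2B$. Subtract a suitable affine function from $\psi$ and use Poincaré's inequality twice. This shows that the oscillation of $\nabla\psi$ on $B$ is $\lesssim\int_{2B}|H|\lesssim1$.

Therefore $\|\zeta\|_\infty\lesssim1$, and so also $\|\zeta\|_2\lesssim1$. Now $\mathcal M=\int\big(\eta_r*(j(u)-j(v))^\sharp\big)\cdot\zeta$, and by step 2 the first factor has norm $\lesssim mn$ in $L^1+L^2$. This proves (13).

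**step 4** The virial inequality.

By (7) and integration by parts,
$$\mathcal M'=\int\Sigma:\nabla^2\varphi+\int\Pi\,\Delta\varphi+\int j\cdot\nabla\varphi_t-\int H:\nabla^2\rho.\tag{14}$$

Differentiating $\det H=\mu$ in time gives $\operatorname{div}(\theta\mu H^{-1}\nabla\varphi_t)=-\operatorname{div}j$. Hence $-\int j\cdot\nabla\varphi_t=\int\theta\mu H^{-1}\nabla\varphi_t\cdot\nabla\varphi_t$, and Cauchy–Schwarz implies
$$-\int j\cdot\nabla\varphi_t\le\int\frac{Hj\cdot j}{\theta\mu}.\tag{15}$$

For the last term of (14), we differentiate $\log\det H=\log\mu$ twice in space, as in the classical estimates of Calabi and Pogorelov. Write $H^{-1}=(H^{kl})$ and sum over repeated indices. Since $\partial_{ab}H_{kl}=\partial_{kl}H_{ab}$,
$$\partial_{ab}\log\mu=H^{kl}\partial_{kl}H_{ab}-W_{ab},\qquad W_{ab}=\operatorname{tr}\big(H^{-1}\partial_aH\,H^{-1}\partial_bH\big).$$
The matrix $W$ is nonnegative, being the Gram matrix of the symmetric matrices $H^{-1/2}\partial_aH\,H^{-1/2}$. Multiply by $-\mu H_{ab}$ and integrate, using $\partial_k(\mu H^{kl})=0$:
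$$-\int\mu H:\nabla^2\log\mu=\int\mu H^{kl}\,\partial_kH_{ab}\,\partial_lH_{ab}+\int\mu H:W\ \ge0 .$$
As $\mu\nabla^2\log\mu=\nabla^2\mu-\mu^{-1}\nabla\mu\otimes\nabla\mu$, this says that
$$\int H:\nabla^2\rho\le\int\frac{H\nabla\rho\cdot\nabla\rho}{\theta\mu}.\tag{16}$$

The right sides of (15) and (16) add up to $\int H:S$. Thus
$$\mathcal M'\ge\int\Pi_1\Delta\varphi+\int P:\nabla^2\varphi-\int\operatorname{tr}S.\tag{17}$$

**step 5** Conclusion.

Put $\alpha=|P|/n^2$ and $\beta=|\nabla^2\varphi|$. In an orthonormal eigenbasis of $H$ we have $P:\nabla^2\varphi=\sum_i(h_i-1)P_{ii}$. When $h_i\ge1$, we use the lower bound on $P$ in (11). When $h_i<1$, we use $|h_i-1|\le\min(1,\beta)$. This gives
$$P:\nabla^2\varphi\ge-Cn^2\big(\beta\min(1,\alpha)+\alpha\min(1,\beta)\big)\ge-2Cn^2\big(\Psi(\alpha)+\Psi(\beta)\big).$$
By (11) and (12), the last two terms of (17) are therefore at least $-Cn^2$.

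The arithmetic-geometric mean inequality gives $\Delta\varphi\ge3\mu^{1/3}-3$. Integrating (17) over $I$ and using (10), (11) and (13), we obtain
$$\int_I\int\Pi_1\,\rho_1^{1/3}\lesssim\theta^{1/3}\int_I\int\Pi_1\,\mu^{1/3}\lesssim m^{2/3}n^2 .$$
Let $r\to0$. Fatou's lemma and $(|w|^2)^\sharp\ge|w|^2$ give (6) for the integral over $\{|w|>2|v|\}$. On the complement, $|w|^{p+5/3}\le(2m)^{2/3}|w|^{p+1}$, which is acceptable by hypothesis. $\square$

We now prove the regularity criterion.

**Proposition 2 (Regularity from one frequency at one time).** *There are $\kappa,\delta,\Lambda,\tau_*>0$, depending only on $p$, with the following property. Let $L\ge1$, and let $u$ be an $H^2$ solution of the equation in (1) on $[-L,T)$, where $T>0$ is maximal. Assume that*
$$\|P_Nu(0)\|_{\dot H^{s_c}}\le\delta\,[N]^\kappa\quad\text{for all }N\in2^{\mathbb Z},\tag{18}$$
$$\sup_{t\ge-1/2}\|e^{i(t+L)\Delta}u(-L)\|_\infty\le1.\tag{19}$$
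*Then $\sup_{t\ge0}\|e^{it\Delta}u(0)\|_\infty\le\Lambda$ and $T>\tau_*$.*

**Proof of Proposition 2**

Let $\gamma=\sigma/12$. We choose $\kappa$ small in terms of $p$, then a small scale $\lambda_*$, and finally $\delta\le1$. Constants in $\lesssim$ may depend on $p$ and $\kappa$, but not on $\lambda$, $\delta$, $L$ or $u$. When working at scale $\lambda$, we write
$$A\lessapprox B\quad\text{for}\quad A\lesssim[\lambda]^{C\kappa}B,\quad\text{where $C$ depends only on $p$.}$$

**step 1** Rough bounds at every scale.

We claim that for every $\lambda\in2^{\mathbb Z}$ and every $t\in[-1,1]$ at which $u_\lambda$ is defined,
$$\|u_\lambda(t)\|_X\lessapprox1,\qquad\int_{|u_\lambda|>1}|u_\lambda(t)|^p\lessapprox\delta^2.\tag{20}$$

By (18) and scaling,
$$\|P_Nu_\lambda(0)\|_{\dot H^{s_c}}\le\delta[\lambda]^\kappa[N]^\kappa.\tag{21}$$
Choose $N_1\le1$ with $N_1\approx[\lambda]^{-2\kappa/\sigma}$, and let $g=P_{\le N_1}u_\lambda(0)$. Since $p>5$, the four numbers
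$$\sigma,\qquad s_1-s_c,\qquad s_c-1,\qquad\tfrac3{p+1}-\sigma$$
are positive. Take $\kappa$ less than half of each. Summing (21) with Bernstein's inequality gives
$$\|g\|_\infty\lesssim\delta,\qquad\|g\|_{\dot H^{s_1}}\lessapprox\delta,\qquad G(u_\lambda(0)-g)\lessapprox\delta^2 .$$

Apply Lemma 2 with the time independent function $v=g$. The error $e=\Delta g-f(g)$ satisfies $\|e\|_\infty\lesssim1$ and, by (4), $\|e\|_{H^1}\lessapprox\delta$. Hence $G(u_\lambda(t)-g)\lessapprox\delta^2$ for the times considered. For small $\delta$ we have $\|g\|_\infty\le\frac12$, and (20) follows.

**step 2** The induction on scales.

For $\lambda\le1$, define
$$J(\lambda)=\int_{-1}^0\int_{|u_\lambda|>\lambda^{3\sigma/4}}|u_\lambda|^p=\lambda^{\sigma-3}\int_{-\lambda^2}^0\int_{|u|>\lambda^{-\sigma/4}}|u|^p .$$
We will prove that
$$J(\lambda)\le\lambda^{\sigma(1+\gamma)}\quad\text{for all }\lambda\le1.\tag{22}$$
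By (20) at scale $1$, we have $J(\lambda)\lesssim\lambda^{\sigma-3}\delta^2$. So for any choice of $\lambda_*$, (22) holds for $\lambda\in[\lambda_*,1]$ once $\delta$ is small.

Now fix $\lambda\le\lambda_*$ and assume (22) at all scales in $[\lambda,1]$. In steps 3 to 6 we prove it at scale $\lambda/2$. Set
$$U=u_\lambda,\qquad\varepsilon=\lambda^\sigma,\qquad a=\varepsilon^{3/4},\qquad c(t)=1_{[-1,0]}(t)\int_{|U|>a}|U(t)|^p .$$
In particular $\int c\,dt\le\varepsilon$.

**step 3** Control of the free waves.

We first show that
$$\sup_{t\ge-\lambda^2/2}\|e^{i(t+\lambda^2)\Delta}u(-\lambda^2)\|_\infty\le\Lambda\tag{23}$$
for a constant $\Lambda=\Lambda(p,\kappa)$. By Duhamel's formula, this free wave equals
$$e^{i(t+L)\Delta}u(-L)-i\sum_{\nu\ge2\lambda}\int_{[-\nu^2,-\nu^2/4]\cap[-L,0]}e^{i(t-t')\Delta}f(u(t'))\,dt' .$$
In the term of index $\nu$ we have $t-t'\ge\nu^2/8$. Rescale that term to $u_\nu$, and apply (5) with $K=\infty$ and (20).

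- If $\nu>1$, use the threshold $1$. The term is $\lesssim\nu^{-\sigma+C\kappa}$ in $L^\infty$.
- If $\nu\le1$, use the threshold $\nu^{3\sigma/4}$. The term is $\lesssim\nu^{-\sigma}\big(J(\nu)+\nu^{9\sigma/8-C\kappa}\big)\lesssim\nu^{\sigma\gamma}$, because $\gamma<\frac18$ and $\kappa$ is small.

Both series converge. With (19), this proves (23).

Next let $t_1\in[-\frac12,0]$ and $K\ge1$. Use Duhamel's formula for $U$ between $-1$ and $t_1$, the rescaled form of (23), and (5) with threshold $a$. Since $\lambda^{-C\kappa}a^{3/2}\le\varepsilon$ for small $\kappa$, we obtain for $t\in[-\frac12,0]$
$$\|P_{\le K}e^{i(t-t_1)\Delta}U(t_1)\|_\infty\lesssim\varepsilon+\int_{-1}^{t_1}\min(K^3,|t-t'|^{-3/2})\,c(t')\,dt'.\tag{24}$$
Note that (24) has no loss of the form $\lambda^{-C\kappa}$.

**step 4** Backward integration of the energy.

Choose $K_0\approx\varepsilon^{-1/3}$, and set on $[-\frac12,0]$
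$$v_0(t)=P_{\le K_0}e^{it\Delta}U(0),\qquad w_0=U-v_0,\qquad n_0=\varepsilon^{(s_c-1)/3}\approx K_0^{1-s_c}.$$
The kernel in (24) is at most $K^3$ and has integral $\lesssim K$. Taking $t_1=0$, and using Bernstein's inequality for $\partial_tv_0=i\Delta v_0$, we find
$$\sup_t\|v_0\|_\infty\lesssim\varepsilon K_0^3\lesssim1,\qquad\int\|v_0\|_\infty\,dt\lesssim\varepsilon K_0,\qquad\int\|\partial_tv_0\|_\infty\,dt\lesssim\varepsilon K_0^3\lesssim1.\tag{25}$$

We apply Lemma 2 to $v_0$, with error $e=-f(v_0)$. By (25), the exponential factor is bounded by a constant. By (4) and (20), $\|e\|_{H^1}\lessapprox\|v_0\|_\infty^{3/2}\lesssim\|v_0\|_\infty$, so
$$\|e\|_{L^1H^1}\lessapprox\varepsilon^{2/3}\le n_0 .$$
At time $0$ we have $w_0(0)=P_{>K_0}U(0)$. Since $(p+1)\sigma-3=2-2s_c$, (21) and Bernstein's inequality give
$$G(w_0(0))\lessapprox K_0^{2-2s_c}+K_0^{(p+1)\sigma-3}\approx n_0^2 .$$
Therefore
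$$\sup_{-1/2\le t\le0}G(w_0(t))\lessapprox n_0^2.\tag{26}$$

**step 5** Forward integration of the mass.

By the weak type $(1,1)$ maximal inequality, there is $t_1\in[-\frac12,-\frac13]$ such that
$$\int_{|t-t_1|\le\tau}c(t)\,dt\lesssim\varepsilon\tau\quad\text{for all }\tau>0.$$
Consequently, for every nonincreasing function $k\ge0$,
$$\int k(|t-t_1|)\,c(t)\,dt\lesssim\varepsilon\int_0^\infty k.\tag{27}$$

Choose $K_1\approx n_0/\varepsilon$. Since $n_0/\varepsilon\ge\varepsilon^{-5/6}$, we have $K_1\ge2K_0$ if $\lambda_*$ is small. On $[t_1,0]$, set
$$v(t)=P_{\le K_1}e^{i(t-t_1)\Delta}U(t_1),\qquad w=U-v .$$
By (24) and (27),
$$\|v(t)\|_\infty\lesssim\varepsilon\,(t-t_1)^{-1/2}.\tag{28}$$
Since $P_{\le K_1}v_0=v_0$, we have $w(t)=w_0(t)-P_{\le K_1}e^{i(t-t_1)\Delta}w_0(t_1)$. Thus (26) gives
$$\sup_{[t_1,0]}\|\nabla w\|_2\lessapprox n_0,\qquad\|w(t_1)\|_2=\|P_{>K_1}w_0(t_1)\|_2\lessapprox\frac{n_0}{K_1}\approx\varepsilon.\tag{29}$$

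Now $iw_t+\Delta w=f(U)$, and $(f-f_a)(U)\bar U$ is real. Hence
$$\frac12\frac d{dt}\|w\|_2^2=\operatorname{Im}\int f_a(U)\bar w-\operatorname{Im}\int(f-f_a)(U)\,\bar v\lesssim\varepsilon\|w\|_2+c(t)\|v(t)\|_\infty,$$
where we used (4) and (20). By (27) and (28), $\int_{t_1}^0c(t)\|v(t)\|_\infty\,dt\lesssim\varepsilon^2$. With (29), this gives
$$\sup_{[t_1,0]}\|w\|_2\lessapprox\varepsilon.\tag{30}$$

**step 6** The gain.

We check the hypotheses of Proposition 1 for $U=v+w$ on $I=[-\frac14,0]$. There, (28) and Bernstein's inequality give
$$\|v\|_\infty\lesssim\varepsilon,\qquad\|\nabla v\|_\infty\lesssim K_1\varepsilon\approx n_0 .$$
Since $\|v\|_X\lessapprox1$, (4) shows that $|v|^{p+1}=|v||f(v)|$ has norm $\lessapprox\varepsilon^2\le n_0^2$ in $L^2\cap L^\infty$.

The difference $w-w_0=v_0-v$ is bounded by a constant, so $|w|^{p+1}\lesssim|w_0|^{p+1}+|w|^2$. By (26) and (30), $\|w\|_{p+1}^{p+1}\lessapprox n_0^2$.

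In view of (29) and (30), Proposition 1 applies with some $m\lessapprox\varepsilon$ and $n\lessapprox n_0$. It yields
$$\int_I\int|w|^{p+\frac53}\lessapprox\varepsilon^{2/3}n_0^2=\varepsilon^{2s_c/3}=\varepsilon^{1-\frac{2\sigma}3}.$$
Split at the height $A=\varepsilon^{-\sigma/2}=\varepsilon^{-1/(p-1)}$:
$$\int_I\int|w|^p\le A^{p-2}\int_I\int|w|^2+A^{-\frac53}\int_I\int|w|^{p+\frac53}\lessapprox\varepsilon^{1+\frac\sigma2}+\varepsilon^{1+\frac\sigma6}.$$

If $\lambda_*$ is small, then $\|v\|_\infty\le a/2$ on $I$, so $|U|\le2|w|$ wherever $|U|>a$. By the second formula for $J$,
$$J(\lambda/2)\lesssim\int_I\int_{|U|>a}|U|^p\lesssim\lambda^{-C\kappa}\lambda^{\sigma(1+2\gamma)}.$$
We fix $\kappa$ so that $C\kappa\le\sigma\gamma/2$ and the earlier smallness conditions hold. We then fix $\lambda_*$ so small that this inequality implies $J(\lambda/2)\le(\lambda/2)^{\sigma(1+\gamma)}$. This closes the induction and proves (22).

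**step 7** Conclusion.

Now (23) holds for every $\lambda\le\lambda_*$. Let $\lambda\to0$. By continuity of $u$ in $H^2\subset L^\infty$, we get $\sup_{t\ge0}\|e^{it\Delta}u(0)\|_\infty\le\Lambda$.

Suppose that $0\le t<\min(1,T)$ and that $|u|\le2\Lambda$ on $[0,t]\times\mathbb R^3$. Duhamel's formula, (5) with threshold $2\Lambda$, and (20) at scale $1$ give
$$\|u(t)\|_\infty\le\Lambda+Ct^{1/4}.$$
By continuity, $|u|\le2\Lambda$ on $[0,\min(\tau_*,T))$ for some $\tau_*=\tau_*(p)>0$. A bounded solution can be continued, so $T>\tau_*$. $\square$

## 4. Proof of the theorems

Let $u$ be the maximal solution of (1), let $t_0\in(0,T)$, and let $N_0$ be dyadic. Suppose that
$$N_0^2t_0\ge1,\qquad\sup_{t\ge t_0/2}\|e^{it\Delta}u_0\|_\infty\le N_0^\sigma.\tag{31}$$
Then the solution $N_0^{-\sigma}u(t_0+N_0^{-2}t,N_0^{-1}x)$ satisfies (19) with $L=N_0^2t_0$. By Proposition 2, either
$$\|P_Nu(t_0)\|_{\dot H^{s_c}}>\delta\,[N/N_0]^\kappa\quad\text{for some }N,\tag{32}$$
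or else
$$T-t_0>\tau_*N_0^{-2}\quad\text{and}\quad\sup_{t\ge0}\|e^{it\Delta}u(t_0)\|_\infty\le\Lambda N_0^\sigma.\tag{33}$$

### 4.1. Proof of Theorem 2

Let $T<\infty$ and $t_0\in[T/2,T)$. Since $\|e^{it\Delta}u_0\|_\infty\lesssim\|u_0\|_{H^2}$, there is $N_*=N_*(u_0,T)$ such that (31) holds for all $N_0\ge N_*$. If
$$N_*\le N_0\le\Big(\frac{\tau_*}{T-t_0}\Big)^{1/2},\tag{34}$$
then (33) fails. So (32) holds, and
$$\delta^2\le\sum_N[N/N_0]^{-2\kappa}\|P_Nu(t_0)\|_{\dot H^{s_c}}^2 .$$

For $t_0$ close to $T$, at least $\frac12|\log(T-t_0)|$ dyadic numbers satisfy (34). Summing over them gives
$$\frac{\delta^2}2|\log(T-t_0)|\le\Big(\sum_{k\in\mathbb Z}2^{-2\kappa|k|}\Big)\sum_N\|P_Nu(t_0)\|_{\dot H^{s_c}}^2\le C(p)\|u(t_0)\|_{\dot H^{s_c}}^2 .$$
This is (2). $\square$

### 4.2. Proof of Theorem 1

The two alternatives exclude each other, and Theorem 2 settles the case $T<\infty$. Assume that $T=\infty$.

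**step 1** A small free wave implies scattering.

We claim that there is $b=b(u_0)>0$ such that (i) holds as soon as
$$\sup_{t\ge0}\|e^{it\Delta}u(t_0)\|_\infty\le b\quad\text{for some }t_0.\tag{35}$$
The $H^1$ norm of $u$ is bounded by the conservation laws. So whenever $\|u\|_\infty\le1$, we have $\|f(u)\|_1+\|f(u)\|_{W^{1,4/3}}\le C(u_0)\|u\|_\infty^2$. By dispersion and $W^{1,4}\subset L^\infty$,
$$\|e^{i\tau\Delta}f(u)\|_\infty\le C(u_0)\min(\tau^{-3/2},\tau^{-3/4})\|u\|_\infty^2\qquad(\tau>0).$$
This kernel is integrable on $(0,\infty)$. For small $b$, Duhamel's formula and continuity give $\|u(t)\|_\infty\le2b$ for all $t\ge t_0$.

By interpolation with the mass, $u(t)$ is then uniformly small in $L^{3(p-1)/2}$ for $t\ge t_0$. The inequalities of Hölder and Gagliardo–Nirenberg give
$$\|f(u)\|_{W^{2,6/5}}\lesssim\|u\|_{3(p-1)/2}^{p-1}\|u\|_{W^{2,6}} .$$
The endpoint Strichartz estimate [KT] bounds $\|u\|_{L^2([t_0,t],W^{2,6})}$ by $C\|u(t_0)\|_{H^2}+C\|f(u)\|_{L^2([t_0,t],W^{2,6/5})}$, and the last term can be absorbed. Hence $f(u)\in L^2([t_0,\infty),W^{2,6/5})$. The dual Strichartz estimate then shows that $e^{-it\Delta}u(t)$ converges in $H^2$.

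**step 2** Growth of the critical norm.

Suppose that (i) fails. By conservation of mass, there is $N_1=N_1(u_0)>0$ such that $\|P_Nu(t)\|_{\dot H^{s_c}}\le\delta$ for all $N\le N_1$ and all $t$.

Let $N_0\le N_1$ satisfy $\Lambda N_0^\sigma\le b$, and let $t_0$ satisfy (31). By step 1, (33) is impossible. So (32) holds, necessarily with $N>N_1$, and
$$\|u(t_0)\|_{\dot H^{s_c}}\ge\delta\,(N_1/N_0)^\kappa.\tag{36}$$

By density of the Schwartz class in $H^2$, we have $\|e^{it\Delta}u_0\|_\infty\to0$ as $t\to\infty$. Thus for each fixed $N_0$, (31) holds for all large $t_0$. As $N_0$ is arbitrarily small, (36) proves (ii).

If also $u_0\in L^1$, then $\|e^{it\Delta}u_0\|_\infty\le Ct^{-3/2}$. For large $t_0$ we may then take $t_0^{-1/2}\le N_0<2t_0^{-1/2}$ in (36), which gives the rate $t_0^{\kappa/2}$. $\square$

## Appendix A: The upper bound in the self similar regime

Assume (3). Constants may now depend on $u$. For $N\ge T^{-1/2}$, consider
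$$U(\tau,x)=N^{-\sigma}u(T+N^{-2}\tau,N^{-1}x),\qquad-1\le\tau<0 .$$
By (3), $U(-1)$ is bounded in $L^\infty\cap\dot H^2$, uniformly in $N$. Let
$$g=P_{\le1}U(-1),\qquad v(\tau)=g\,e^{-i(\tau+1)|g|^{p-1}} .$$
Then $G(U(-1)-g)\lesssim1$. Also $iv_\tau=f(v)$, so the error in Lemma 2 is $e=\Delta v$.

The derivatives of $g$ of order at most three are bounded in $L^\infty$, and those of order two and three are bounded in $L^2$. Moreover $\|\nabla g\|_4^2\lesssim\|g\|_\infty\|\nabla^2g\|_2\lesssim1$. The chain rule gives
$$\|v\|_\infty+\|v_\tau\|_\infty+\|e\|_\infty+\|e\|_{H^1}\lesssim1 .$$
By Lemma 2, $\|U(\tau)-v(\tau)\|_2\lesssim1$ on $[-1,0)$. Since $\|P_1v\|_2\lesssim\|\Delta v\|_2$, scaling back gives
$$\|P_Nu(t)\|_{\dot H^{s_c}}\lesssim1\qquad\text{for }T^{-1/2}\le N\le(T-t)^{-1/2}.$$

The lower frequencies contribute $O(1)$ to $\|u(t)\|_{\dot H^{s_c}}^2$, by conservation of mass. The higher ones contribute $O(1)$, by the $\dot H^2$ bound in (3). Hence $\|u(t)\|_{\dot H^{s_c}}^2\lesssim|\log(T-t)|$ for $t$ close to $T$.
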